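\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lspan}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\bf Agnostic Learning of Halfspaces on the Hypercube:\\ Truncation and a Constant-Factor Approximation}
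\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a halfspace from adversarially labeled examples is a basic problem in machine learning and theoretical computer science. For Gaussian examples, polynomial time algorithms reach error $O(\opt)+\eps$, where $\opt$ is the error of the best halfspace. The discrete counterpart of this result has remained open: {\em Can one come within a constant factor of the best halfspace in polynomial time when the examples are uniform on the Boolean hypercube?} The best earlier guarantee we know of is $O(\opt^{1/25})+\eps$.

We answer this question affirmatively. Our algorithm runs in time $\poly(n,1/\eps)$ and returns a majority of halfspaces with error $O(\opt)+\eps$. The same error bound holds for every marginal whose density with respect to the uniform one is polynomially bounded, and also when the adversary corrupts points as well as labels. The proof resembles the argument by which Straszak and Vishnoi bound the bit complexity of maximum entropy distributions: find a good basis for the large part of a linear form, and then truncate that part. We show that if a distribution has min-entropy within $k$ of the maximum, then one basis of $O(k)$ vectors is good for all halfspaces at once, and that it can be computed in time $\poly(n,2^k)$.
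\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A halfspace is a function $f(x)=\sign(\ip wx-t)$, where $\sign(0)=1$. For a distribution $\cD$ on $\cube\times\{\pm1\}$, let $\err_\cD(h)=\Pr_{(x,y)\sim\cD}[h(x)\ne y]$ and
\[
\opt=\min\{\err_\cD(f): f\text{ is a halfspace}\}.
\]
In agnostic learning \cite{KSS94} one receives samples from $\cD$ and has to find a hypothesis $h$ whose error is comparable to $\opt$. Nothing is assumed about the labels.

Two obstacles determine what one can hope for in polynomial time. If the distribution of $x$ is arbitrary, then no constant-factor approximation exists, under an average-case hardness assumption \cite{Dan16}. If $x$ is uniform on $\cube$, then error $\opt+\eps$ is achievable in time $n^{\poly(1/\eps)}$, but a running time of $\poly(n,1/\eps)$ would give a much faster algorithm for learning parity with noise \cite{KKMS08}. This leads to the following question: {\em for uniform $x\in\cube$, can error $O(\opt)+\eps$ be achieved in time $\poly(n,1/\eps)$?}

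\paragraph{Continuous marginals.}
The analogous question for continuous distributions is well understood. After the work of \cite{KKMS08,KLS09}, Awasthi, Balcan and Long \cite{ABL17} obtained error $O(\opt)+\eps$ for origin-centered halfspaces under isotropic log-concave distributions. Daniely \cite{Dan15} brought the constant arbitrarily close to $1$ on the sphere. Diakonikolas, Kane and Stewart \cite{DKS18} obtained a constant factor for general halfspaces under the Gaussian distribution, even when points are corrupted. These algorithms rely on anti-concentration: a narrow band around any hyperplane has small probability.

\paragraph{The hypercube and large weights.}
Anti-concentration fails on the hypercube. A hyperplane may contain half of the points, and a halfspace may need weights of size $2^{\Omega(n\log n)}$ \cite{Has94}. De, Diakonikolas, Feldman and Servedio \cite{DDFS14} obtained error $2^{-\Omega(\log^{1/3}(1/\opt))}+\eps$ in time quasi-polynomial in $1/\eps$. The first fully polynomial algorithm is recent and is due to Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV25}. Its error is $O(\opt^{1/25})+\eps$, and to our knowledge this is the best bound so far.

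We obtain $O(\opt)+\eps$. Our way of handling large weights has a parallel in a different subject. Straszak and Vishnoi \cite{SV19} showed that a dual solution of the maximum entropy program, however long, can be replaced by a short one by writing it in a suitable basis and capping its coefficients. We prove a statement of this kind for halfspaces under distributions of nearly maximal entropy. These are the distributions that a smooth boosting algorithm produces.

\section{Our results}

\subsection{Agnostic learning within a constant factor}

Call a distribution on $\cube$ {\em $B$-dense} if it gives each point probability at most $B2^{-n}$. The uniform distribution is the case $B=1$.

\begin{theorem}[Constant-factor agnostic learning]\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following property. It is given $\eps\in(0,1)$, $B\ge1$ and samples from a distribution $\cD$ on $\cube\times\{\pm1\}$ whose marginal on $\cube$ is $B$-dense. It runs in time $\poly(n,B,1/\eps)$ and, with probability at least $0.9$, outputs a majority of halfspaces $h$ such that
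\[
\err_\cD(h)\le C\cdot\opt+\eps .
\]
\end{theorem}

The constant $C$ does not depend on $B$, and the algorithm need not know the marginal. For example, the points may be uniform on an unknown set of inverse polynomial measure. The proof is in Section~\ref{sec:learn}.

The constant $C$ and the degree of the polynomial are large, and we have not optimized them. Unlike the algorithm of \cite{CKSV25}, ours does not output a single halfspace. We leave open whether it can be made to do so, and whether $C$ can be taken arbitrarily close to $1$.

\subsection{Truncation of halfspaces}

\begin{definition}[Deficiency]
A distribution $\mu$ on $\cube$ has {\bf deficiency $k$} if it is $e^k$-dense, that is, if its min-entropy is at least $n\ln2-k$.
\end{definition}

Let $\clip_\Delta(t)=\max(-\Delta,\min(t,\Delta))$. Theorem~\ref{thm:main} rests on the following structural result.

\begin{theorem}[Truncation -- informal; see Theorem~\ref{thm:trunc}]\label{thm:trunc-informal}
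From unlabeled samples of a distribution $\mu$ of deficiency $k$ one can compute, in time $\poly(n,2^k)$, a subspace $S$ of dimension $O(k)$ with the following property. Every origin-centered halfspace $f$ either has a weight vector in $S$, or has a weight vector $a+b$ with $a\in S$ and $b\perp S$ for which
\[
g(x)=\clip_\Delta\ip ax+\ip bx
\]
satisfies $\E_\mu[g^2]=O(1)$ and $\E_\mu[fg]=\Omega(1)$. Here $\Delta$ is an absolute constant.
\end{theorem}

We will take $k\approx\ln(B/\eps)$ and search $S$ in time exponential in its dimension. It is therefore important that the dimension is linear in $k$.

\subsection{Contaminated examples}

The guarantee persists when the adversary may also move points.

\begin{theorem}[Contamination]\label{thm:contam}
Let $\cD^\star$ have a $B$-dense marginal and labels given by a halfspace $f$. Given samples from any distribution $\cD$ on $\cube\times\{\pm1\}$ within total variation distance $\eta$ of $\cD^\star$, one can find in time $\poly(n,B,1/\eps)$, with probability at least $0.9$, a majority of halfspaces $h$ with
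\[
\Pr_{\cD^\star}[h(x)\ne f(x)]\le O(\eta)+\eps .
\]
\end{theorem}

For the uniform marginal, the earlier bound in this model was $\eta^{\Omega(1)}+\eps$ \cite{CKSV25}. The proof is in Section~\ref{sec:contam}.

\section{Technical overview}

\paragraph{Theorem~\ref{thm:main} -- earlier approaches and their limits.}
The algorithm of \cite{CKSV25} splits the weights into a head, on which they may be huge, and a tail, which behaves like a Gaussian. To make the Gaussian approximation accurate, the head must contain $\poly(1/\eps)$ coordinates. It is learned from a sample small enough to contain no noise, and this forces a polynomial loss in the error.

A second approach is smooth boosting \cite{Ser03}, which was applied to log-concave marginals in \cite{KLS09}. To reach error $\tau$, the booster reweights examples by factors of at most $1/\tau$. For $\tau=C\cdot\opt$, the reweighted distribution $\mu$ has deficiency $k\approx\ln(B/\tau)$, and the best halfspace $f(x)=\sign\ip wx$ errs on at most a $1/C$ fraction of it. It remains to find a hypothesis correlated with the labels under $\mu$. The obvious witness for such a correlation is the linear form $\ip wx$. However, almost all of its norm may come from a tiny part of $\mu$, and the adversary can change the labels on that part.

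\paragraph{Theorem~\ref{thm:trunc-informal} -- proof overview.}
In \cite{SV19}, a long dual vector is expanded in the normals of the constraints that are tight at a vertex, and each coefficient is capped at a value $\Delta$. This does little harm, because a capped term either vanishes at a given point or still dominates there. Our argument has a similar outline, although we use no theorem from that paper. There is no polytope to supply a basis, so we have to construct one, and we cap the value of the large part instead of its coefficients.

\paragraph{Step (a) Light tails.}
We first remove $O(k)$ directions so that, in each remaining direction $b$, the form $\ip bx$ has second moment close to $1$ and little of that moment comes from large values. Let $u$ be a noisy copy of $x$. If $\ip bx$ has a heavy tail, then $u$ predicts it better than it would under the uniform distribution. The total excess predictability is at most $2k$, so there are few such directions, and regression finds them. This bound is a conditional version of Chang's inequality; compare \cite{IMR14}. Reducing the dimension through low-degree correlations is familiar from the Gaussian setting \cite{DKKTZ21}. Here we need polynomials of degree about $\sqrt k$, which become affordable after cubic polynomials have reduced the dimension to $O(k^4)$.

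\paragraph{Step (b) Good basis.}
The truncated form $g$ is useless if its two terms cancel. In that case $\ip{a+b}x$ is small on almost all of $\mu$. We can detect this: the term $\clip_\Delta\ip ax$ can be guessed from a list of size $\poly(n,2^k)$, and its correlation with $x$ reveals $b$. We then add a vector of this kind to the basis, and delete basis vectors that have come close to the span of the others. The entropy bound keeps the basis small. A volume argument, as for barycentric spanners \cite{AK08}, shows that the number of exchanges is polynomial in the {\em bit complexity} of the weights.

\paragraph{Step (c) Truncation.}
Where $|\ip ax|\le\Delta$, truncation changes nothing. Elsewhere it preserves the sign of the form unless $|\ip bx|\ge\Delta$. By (a) the resulting loss is small, and by (b) it is smaller than $\E|g|$.

\medskip
Since $g$ is bounded in $L^2(\mu)$, its correlation with $f$ survives a small constant fraction of wrong labels. If $S$ contains the vector $\E[yx]$, then the term $\ip bx$ is uncorrelated with $y$. Hence some halfspace with weights in $S$ is correlated with $y$, and exhaustive search finds one.

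\section{Proof of the tail bound}\label{sec:tails}

In Sections~\ref{sec:tails} and~\ref{sec:trunc}, $\mu$ has deficiency $k$ and $x\sim\mu$. Increasing $k$ only weakens this assumption, so we take $k$ to be an integer that is large compared with all fixed constants. We write $\cU$ for the uniform distribution, $\norm w$ for the Euclidean norm of a vector, $\norm X_p$ for the $L^p$ norm of a random variable, $P_V$ for the orthogonal projection onto $V$, and $t_+=\max(t,0)$. We will use the inequality
\begin{equation}\label{eq:elem}
(t-s)_+\le t^2/(4s)\qquad(s>0).
\end{equation}

A procedure is {\em efficient} if, for any given $\beta>0$, it succeeds with probability $1-\beta$ using time and samples polynomial in $n$, $2^k$, $1/\beta$ and the length of its input. Every call uses fresh samples. Thus polynomially many calls can be made to succeed together, and we assume in the proofs that they do. Subspaces are represented by rational bases.

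\begin{theorem}[Light tails]\label{thm:tails}
For every fixed $\delta\in(0,1)$ there is a constant $L$ such that one can efficiently compute a subspace $S_0$ of dimension $O(k)$ for which every unit vector $z\perp S_0$ satisfies
\begin{equation}\label{eq:tails}
\bigl|\E\ip zx^2-1\bigr|\le\delta
\qquad\text{and}\qquad
\norm{(|\ip zx|-L)_+}_2\le\delta .
\end{equation}
\end{theorem}

We first collect a few facts. Obtain $u$ from $x$ by flipping each coordinate independently with probability $1/4$, and let $v=x-u/2$. For a unit vector $z$ put
\[
X=\ip zx,\qquad Y=\ip zu,\qquad Z=Y-X/2 .
\]
Given $x$, the variable $Z$ has mean $0$ and variance $3/4$, and $\Pr[|Z|>t]\le2e^{-t^2/2}$ by Hoeffding's inequality. Therefore
\begin{equation}\label{eq:basic}
\E[Y\mid x]=\frac X2,\quad \E Y^2=\frac{\E X^2+3}4,\quad \norm Z_4\le2,\quad
\ip zv=\frac32Y-2Z=\frac34X-\frac12Z .
\end{equation}
The law of $(x,u)$ has density at most $e^k$ with respect to its law when $x\sim\cU$. In the latter case $u$ is uniform, and $\E_\cU Y^{2k}\le(2k)^k$ by Khintchine's inequality. So, with $K=2e$,
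\begin{equation}\label{eq:moments}
\E Y^{2j}\le(\E Y^{2k})^{j/k}\le(Kk)^j\qquad(1\le j\le k).
\end{equation}
Finally, if $x\sim\cU$, then given $u$ the coordinates of $x$ are independent with means $u_i/2$. By Hoeffding's lemma, every function $r:\cube\to\R^n$ satisfies
\begin{equation}\label{eq:mgf}
\E_\cU\exp\bigl(\ip v{r(u)}-\tfrac12\norm{r(u)}^2\bigr)\le1 .
\end{equation}

\begin{lemma}[Few directions are predictable]\label{lem:predict}
Let $m$, $\Gamma\ge1$ and $1/\theta\ge1$ be at most $\poly(n,2^k)$. Let $\Phi:\cube\to\R^m$ be computable in time $\poly(n,2^k)$, with $\E\norm{\Phi(u)}^4\le\Gamma$. One can efficiently compute a subspace $V$ of dimension $O(k/\theta^2)$ such that, for all unit vectors $z\perp V$ and all $c\in\R^m$ with $\norm c\le\Gamma$,
\[
\bigl|\E[\ip zv\ip c{\Phi(u)}]\bigr|\le\theta\bigl(\norm{\ip c{\Phi(u)}}_2+1\bigr).
\]
\end{lemma}

\begin{proof}
Define
\[
M=\E[v\,\Phi(u)^\top],\qquad G=\E[\Phi(u)\Phi(u)^\top]+\Gamma^{-2}I,\qquad J=MG^{-1}M^\top,
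\]
and let $r(u)=MG^{-1}\Phi(u)$. Then $\E\ip v{r(u)}=\tr J$ and $\E\norm{r(u)}^2\le\tr J$. By Jensen's inequality, the density bound and \eqref{eq:mgf},
\begin{equation}\label{eq:trace}
\tfrac12\tr J\le\E\bigl[\ip v{r(u)}-\tfrac12\norm{r(u)}^2\bigr]\le k .
\end{equation}
The entries of $v\Phi^\top$ and $\Phi\Phi^\top$ have second moments $O(\Gamma)$, and $G\succeq\Gamma^{-2}I$. So empirical means efficiently give a symmetric matrix $\hat J$ within $\theta^2/4$ of $J$ in operator norm. Let $V$ be spanned by the eigenvectors of $\hat J$ with eigenvalue above $\theta^2/2$. By Weyl's inequality, $\dim V\le4\tr J/\theta^2$. For unit $z\perp V$ we have $z^\top Jz\le3\theta^2/4$. After replacing $V$ by a nearby rational subspace, we still have $z^\top Jz\le\theta^2$. The claim follows from
\[
|z^\top Mc|\le(z^\top Jz)^{1/2}(c^\top Gc)^{1/2}
\qquad\text{and}\qquad
c^\top Gc\le\norm{\ip c{\Phi(u)}}_2^2+1. \qedhere
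\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
We apply Lemma~\ref{lem:predict} three times.

\medskip\noindent{\bf Step 1: cubic features.}
Take $\Phi(u)=u^{\otimes3}$, $\Gamma=n^6$ and $\theta=((Kk)^{3/2}+1)^{-1}$. We get a subspace $U$ of dimension $N=O(k^4)$. For unit $z\perp U$, the choice $c=z^{\otimes3}$ and \eqref{eq:moments} give $\E[\ip zvY^3]\le1$. By \eqref{eq:basic} and H\"older's inequality,
\[
\tfrac32\norm Y_4^4\le1+4\norm Y_4^3 ,
\]
so $\norm Y_4\le3$. Since $X=2\E[Y\mid x]$, we conclude that
\begin{equation}\label{eq:fourth}
\norm{\ip zx}_4\le6\qquad\text{for all unit }z\perp U .
\end{equation}

\medskip\noindent{\bf Step 2: linear features.}
Take $\Phi(u)=u$, $\Gamma=n^2$ and $\theta=\delta/8$. We get a subspace $V$ of dimension $O(k)$. For unit $z\perp V$ let $\rho=\E X^2-1$. By \eqref{eq:basic}, $\E[\ip zvY]=\frac38\rho$ and $\norm Y_2\le1+|\rho|/8$. Hence $\frac38|\rho|\le\theta(2+|\rho|/8)$, which gives $|\rho|\le\delta$.

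\medskip\noindent{\bf Step 3: features of degree $O(\sqrt k)$ on $U$.}
Set
\[
\xi=\delta^2/200,\qquad \ell=\xi^{-2},\qquad T=4\sqrt{Kk},\qquad D=\lceil12T/\xi\rceil .
\]
Let $\Phi(u)$ be the concatenation of the tensors $(P_Uu)^{\otimes j}$ for $0\le j\le D$, written in an orthonormal basis of $U$. As $k$ is large, $2D\le k$, and \eqref{eq:moments} gives $\E\norm{P_Uu}^{4D}\le(NKk)^{2D}$. Hence the length of $\Phi$ and $\E\norm{\Phi(u)}^4$ are both at most $2^{O(\sqrt k\log k)}\le2^k$. The lemma, with $\Gamma=2^k$ and $\theta=\xi$, yields a subspace $V'$ of dimension $O(k)$.

Fix a unit vector $z\in U$ orthogonal to $V+V'$. Let $\psi(t)=t-\clip_\ell(t)$ and $\sigma=\norm{\psi(Y)}_2$. By Step 2 and \eqref{eq:basic}, each of $\sigma$, $\norm Y_2$ and $\norm{\ip zv}_2$ is at most $2$. We show that $\sigma$ is small.

We use standard facts on polynomial approximation \cite{Riv69}. The function $\psi$ is $1$-Lipschitz, so by Jackson's theorem some polynomial $p$ of degree at most $D$ has $|p-\psi|\le6T/D\le\xi/2$ on $[-T,T]$. In particular $|p|\le2T$ there. By the extremal property of Chebyshev polynomials, $|p(t)|\le2T(2|t|/T)^D$ for $|t|>T$, and so $|p(t)-\psi(t)|\le3T(2|t|/T)^D$ for these $t$. With \eqref{eq:moments} this gives
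\[
\norm{p(Y)-\psi(Y)}_2\le\frac\xi2+3T\Bigl(\frac{4Kk}{T^2}\Bigr)^{D/2}=\frac\xi2+3T\,2^{-D}\le\xi .
\]
Expanding $p$ in Chebyshev polynomials on $[-1,1]$ shows that its coefficients have total absolute value at most $T2^{O(D)}\le\Gamma$. As $z\in U$, we have $p(Y)=\ip c{\Phi(u)}$ with $\norm c\le\Gamma$. Therefore
\[
\E[\ip zv\psi(Y)]\le2\xi+\xi(\sigma+\xi+1)\le6\xi .
\]
On the other hand, $t\psi(t)\ge\psi(t)^2$, and $\psi$ vanishes on $[-\ell,\ell]$. By \eqref{eq:basic} and the inequalities of H\"older and Markov,
\[
\E[\ip zv\psi(Y)]\ge\tfrac32\sigma^2-2\sigma\norm Z_4\Pr[|Y|>\ell]^{1/4}
\ge\tfrac32\sigma^2-8(4/\ell^2)^{1/4}\ge\tfrac32\sigma^2-12\xi .
\]
Thus $\sigma^2\le12\xi$. The function $|\psi(t)|=(|t|-\ell)_+$ is convex, so Jensen's inequality gives
\begin{equation}\label{eq:inU}
\norm{(|X|-2\ell)_+}_2\le2\sigma\le\delta/2 .
\end{equation}

\medskip\noindent{\bf Conclusion.}
Let $S_0=V+P_U(V+V')$, which has dimension $O(k)$, and let $z\perp S_0$ be a unit vector. The first bound in \eqref{eq:tails} is Step 2. For the second, write $z=z_1+z_2$ with $z_1=P_Uz$. Both parts have norm at most $1$. The vector $z_1$ lies in $U$ and is orthogonal to $V+V'$, so \eqref{eq:inU} gives $\norm{(|\ip{z_1}x|-2\ell)_+}_2\le\delta/2$. By \eqref{eq:elem} and \eqref{eq:fourth}, $\norm{(|\ip{z_2}x|-18/\delta)_+}_2\le\delta/2$. The theorem follows with $L=2\ell+18/\delta$.
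\end{proof}

\section{Proof of the truncation theorem}\label{sec:trunc}

We now state Theorem~\ref{thm:trunc-informal} precisely. A vector $w$ {\em represents} $f:\cube\to\{\pm1\}$ if $f(x)\ip wx>0$ for all $x\in\cube$. A function that has such a representation is a {\em homogeneous halfspace}.

\begin{theorem}[Truncation]\label{thm:trunc}
There are absolute constants $\Delta\ge1$ and $\kappa\in(0,1)$ such that the following holds. Given $\chi\in\Q^n$ and samples from a distribution $\mu$ of deficiency $k$, one can efficiently compute a subspace $S\ni\chi$ of dimension $O(k)$ such that every homogeneous halfspace $f$ satisfies one of the following.
\begin{enumerate}
\item Some vector in $S$ represents $f$.
\item There are $a\in S$ and a unit vector $b\perp S$ such that $a+b$ represents $f$, and $g(x)=\clip_\Delta\ip ax+\ip bx$ satisfies
\[
\norm g_2\le\Delta+2\qquad\text{and}\qquad\E[f(x)g(x)]\ge\kappa/3 .
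\]
\end{enumerate}
\end{theorem}

We need three lemmas. The first bounds the number of well-separated directions in which $\mu$ is concentrated. It uses a special case of the Hanson--Wright inequality \cite{RV13}: there is an absolute constant $c_1>0$ such that every orthogonal projection $P$ of rank $d$ satisfies
\begin{equation}\label{eq:hw}
\Pr_{x\sim\cU}\bigl[\norm{Px}^2\le d/4\bigr]\le2e^{-c_1d}.
\end{equation}
Let $H$ be the binary entropy function in nats, and fix $p_0\in(0,1/4]$ with $H(2p_0)\le c_1/8$. Call a vector $w$ {\em thin} if $\Pr_\mu[|\ip wx|>1]\le p_0$.

\begin{lemma}[Few directions are thin]\label{lem:thin}
Let $w_1,\dots,w_m$ be thin vectors, each at distance at least $4$ from the span of the others. Then $m=O(k)$.
\end{lemma}

\begin{proof}
By Markov's inequality, with probability at least $1/2$ the point $x$ violates at most $2p_0m$ of the inequalities $|\ip{w_i}x|\le1$. There are at most $e^{H(2p_0)m}$ index sets of size at most $2p_0m$. Hence, for some $I\subseteq[m]$ with $|I|\ge m/2$, the set $\Omega=\{x:|\ip{w_i}x|\le1\text{ for all }i\in I\}$ satisfies
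\[
\cU(\Omega)\ge e^{-k}\mu(\Omega)\ge\tfrac12e^{-k-c_1m/8}.
\]
Let $A$ be the matrix with rows $w_i$, $i\in I$. The $i$th diagonal entry of $(AA^\top)^{-1}$ is the inverse square of the distance from $w_i$ to the span of the other rows. So $\tr(AA^\top)^{-1}\le|I|/16$, and the number $d$ of eigenvalues of $AA^\top$ that are at least $8$ satisfies $d\ge|I|/2\ge m/4$. Let $P$ project onto the corresponding right singular vectors of $A$. For $x\in\Omega$,
\[
8\norm{Px}^2\le\norm{Ax}^2\le|I|\le2d .
\]
By \eqref{eq:hw}, $\cU(\Omega)\le2e^{-c_1m/4}$. Comparing the two bounds gives $m\le8(k+2)/c_1$.
\end{proof}

The second lemma concerns exhaustive search in dimension $O(k)$. Put $R=n^{n+1}$.

\begin{lemma}[Search in low dimension]\label{lem:search}
Let $S$ be a subspace of dimension $O(k)$ and let $\zeta>0$ be a constant. Both of the following can be done efficiently.
\begin{enumerate}
\item Compute a list $\cH$ of halfspaces such that every halfspace $\sign(\ip ax-t)$ with $a\in S$ and $t\in\R$ differs from some member of $\cH$ with probability at most $\zeta$.
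\item Given $z\in\Q^n$, let $\pi(a)=\Pr[|\ip{a+z}x|>1/40]$. Either find $a\in S\cap[-R,R]^n$ with $\pi(a)\le p_0$, or correctly report that $\pi(a)>p_0/4$ for all $a\in S\cap[-R,R]^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the sets on which two halfspaces with weights in $S$ differ, and the sets $\{x:|\ip{a+z}x|>1/40\}$ with $a\in S$. Both families have VC dimension $O(k)$. By uniform convergence \cite{VC71}, with probability $1-\beta$ a sample of $m=O(k+\log(1/\beta))$ points estimates the probabilities of all these sets to within $\min(\zeta,p_0/4)$. Note that $2^m=\poly(2^k,1/\beta)$.

For part 1, go through the $2^m$ sign patterns on the sample. For each, use linear programming to find a halfspace with weights in $S$ that realizes it, if there is one, and put it in $\cH$. Two such halfspaces that agree on the sample differ with probability at most $\zeta$.

For part 2, go through all subsets of at least $(1-p_0/2)m$ sample points. For each, use linear programming to look for $a\in S\cap[-R,R]^n$ with $|\ip{a+z}x|\le1/40$ on the subset. Any solution has $\pi(a)\le3p_0/4$. Conversely, any $a\in S\cap[-R,R]^n$ with $\pi(a)\le p_0/4$ solves one of these programs.
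\end{proof}

We now fix the constants, all of them rational. Choose $\delta>0$ with $(480\delta)^2\le p_0/8$. Let $L$ and $S_0$ be given by Theorem~\ref{thm:tails} for this $\delta$, and set
\[
\Delta=7L,\qquad\kappa=\frac{\delta^2}{8L}.
\]
Increasing $L$ preserves \eqref{eq:tails}, so we may assume $4/\Delta^2\le p_0/8$.

\begin{lemma}[Good basis]\label{lem:basis}
One can efficiently compute a subspace $S$ of dimension $O(k)$, containing $S_0$ and $\chi$, such that for all $a\in S\cap[-R,R]^n$ and all unit vectors $b\perp S$,
\[
\E\bigl|\clip_\Delta\ip ax+\ip bx\bigr|\ge\kappa .
\]
\end{lemma}

\begin{proof}
Let $q=\lceil2\Delta/\delta\rceil$ and $\zeta=(\delta/(4\Delta))^2$. We maintain a set $W$ of linearly independent thin vectors, initially empty, and repeat the following.
\begin{enumerate}
\item Put $S=S_0+\lspan(\chi)+\lspan(W)$ and $Q=I-P_S$. Compute the list $\cH$ of Lemma~\ref{lem:search}.
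\item For every function $\varphi=\frac\Delta q(h_1+\dots+h_q)$ with $h_j\in\cH$, compute by sampling a vector $\hat b\perp S$ within distance $\delta$ of $-Q\,\E[\varphi(x)x]$. If $0.9\le\norm{\hat b}\le1.1$, run part 2 of Lemma~\ref{lem:search} with $z=\hat b$.
\item If none of these searches finds a vector, output $S$. Otherwise, take a vector $a'$ found for some $\hat b$. Round each coordinate of $20(a'+\hat b)$ to the nearest multiple of $1/n$, and add the result $w$ to $W$.
\item While some vector of $W$ is at distance less than $4$ from the span of the others, delete one such vector.
\end{enumerate}

\noindent{\bf Dimension and running time.}
Rounding moves the vector by at most $1/2$ and changes its inner product with any $x\in\cube$ by at most $1/2$. So $w$ is thin, and
\[
\dist(w,S)\ge20\cdot0.9-\tfrac12\ge16 .
\]
Also $\norm w\le2^{O(n\log n)}$, so the vectors in $W$ have polynomial bit length throughout. After item 4, Lemma~\ref{lem:thin} gives $|W|=O(k)$. Thus $\dim S=O(k)$ in every iteration and, as $q$ is a constant, every iteration is efficient.

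Let $\mathrm{vol}(W)$ be the $|W|$-dimensional volume of the parallelepiped spanned by $W$, with $\mathrm{vol}(\emptyset)=1$. An insertion multiplies it by at least $16$, and a deletion divides it by less than $4$. Hence either operation at least doubles $\mathrm{vol}(W)/8^{|W|}$. This quantity starts at $1$ and never exceeds $2^{O(n^2\log n)}$, so there are $O(n^2\log n)$ iterations.

\medskip\noindent{\bf Correctness.}
Suppose that in some iteration there are $a\in S\cap[-R,R]^n$ and a unit vector $b\perp S$ such that $g=\clip_\Delta\ip ax+\ip bx$ has $\E|g|<\kappa$. We show that this iteration does not output $S$.

Since $\Delta=7L$, we have $|g|\le\min(|g|,8L)+(|\ip bx|-L)_+$. By \eqref{eq:tails},
\[
\norm g_2\le\sqrt{8L\kappa}+\delta=2\delta .
\]
Divide $[-\Delta,\Delta]$ into $q$ equal intervals with midpoints $t_1,\dots,t_q$. For every real $t$, the number $\frac\Delta q\sum_j\sign(t-t_j)$ is within $\Delta/q\le\delta/2$ of $\clip_\Delta(t)$. Replacing each halfspace $\sign(\ip ax-t_j)$ by its approximation in $\cH$ costs at most $2\Delta\sqrt\zeta=\delta/2$ in $L^2$ in total. So one of the functions in item 2 has $\norm{\varphi-\clip_\Delta\ip ax}_2\le\delta$, and hence
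\[
\norm{\varphi+\ip bx}_2\le3\delta .
\]
Let $\Sigma=\E[xx^\top]$. As $S\supseteq S_0$, the first bound in \eqref{eq:tails} says that $Q\Sigma Q-Q$ has operator norm at most $\delta$. In particular $\norm{Q\Sigma b-b}\le\delta$, and $\norm{\ip zx}_2\le\sqrt2\norm z$ for all $z\perp S$. By Cauchy--Schwarz,
\[
\norm{Q\,\E[\varphi(x)x]+Q\Sigma b}=\max_{z\perp S,\ \norm z=1}\E\bigl[(\varphi(x)+\ip bx)\ip zx\bigr]\le5\delta .
\]
So the vector $\hat b$ computed for this $\varphi$ has $\norm{\hat b-b}\le7\delta$, and its norm lies in $[0.9,1.1]$.

Whenever $|\ip ax|\le\Delta$ we have $\ip{a+\hat b}x=g(x)+\ip{\hat b-b}x$, and the right side has $L^2$ norm at most $12\delta$. Moreover $\norm{\clip_\Delta\ip ax}_2\le2\delta+\sqrt2\le2$, so $\Pr[|\ip ax|>\Delta]\le4/\Delta^2$. Therefore
\[
\Pr\bigl[|\ip{a+\hat b}x|>1/40\bigr]\le\frac4{\Delta^2}+(480\delta)^2\le\frac{p_0}4 .
\]
Thus the search with $z=\hat b$ finds a vector.
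\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Let $S$ be given by Lemma~\ref{lem:basis}, and let $f$ be a homogeneous halfspace. We use the classical bound on the bit complexity of its weights \cite{MTT61}. The polyhedron $\{w:f(x)\ip wx\ge1\text{ for all }x\in\cube\}$ is nonempty and contains no line, so it has a vertex $w$. By Cramer's rule and Hadamard's inequality, $|w_i|\le n^{n/2}$ for all $i$.

If $\dist(w,S)<1/\sqrt n$, then $P_Sw$ represents $f$ and the first alternative holds. Otherwise write $w/\dist(w,S)=a+b$, with $a\in S$ and a unit vector $b\perp S$. Then $\norm a\le n^{n/2+1}\le R$, so $\E|g|\ge\kappa$ by Lemma~\ref{lem:basis}. The bound $\norm g_2\le\Delta+2$ follows from \eqref{eq:tails}. We claim that, for every $x$,
\begin{equation}\label{eq:pointwise}
f(x)g(x)\ge|g(x)|-2(|\ip bx|-\Delta)_+ .
\end{equation}

\noindent{\bf Case 1: $|\ip ax|\le\Delta$.} Then $g(x)=\ip{a+b}x$, so $f(x)g(x)=|g(x)|$.

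\medskip\noindent{\bf Case 2: $|\ip ax|>\Delta$.} By symmetry assume $\ip ax>\Delta$, so that $g(x)=\Delta+\ip bx<\ip{a+b}x$. If $g(x)>0$, then $f(x)=1$ and $f(x)g(x)=|g(x)|$. If $g(x)\le0$, then $|g(x)|=(|\ip bx|-\Delta)_+$, and the right side of \eqref{eq:pointwise} equals $-|g(x)|$.

\medskip
Finally, apply \eqref{eq:elem} with $t=(|\ip bx|-L)_+$ and $s=6L$. By \eqref{eq:tails},
\[
\E(|\ip bx|-\Delta)_+\le\frac{\delta^2}{24L}=\frac\kappa3 .
\]
Taking expectations in \eqref{eq:pointwise} gives $\E[fg]\ge\kappa/3$.
\end{proof}

\section{Learnability of halfspaces}\label{sec:learn}

We first derive a weak learner from Theorem~\ref{thm:trunc}, and then boost it.

\begin{lemma}[Weak learning]\label{lem:weak}
There are absolute constants $\eta_0,\gamma>0$ with the following property. Suppose that the marginal of $x$ has deficiency $k$, and that $\Pr[f(x)\ne y]\le\eta_0$ for some homogeneous halfspace $f$. Then, from samples of $(x,y)$, one can efficiently find a halfspace $h$ with $\E[yh(x)]\ge\gamma$.
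\end{lemma}

\begin{proof}
Put $\gamma=\kappa/(32\Delta)$ and $\eta_0=\bigl(\kappa/(24(\Delta+2))\bigr)^2$. Compute $\chi$ within distance $\kappa/8$ of $\E[yx]$, and let $S\ni\chi$ be given by Theorem~\ref{thm:trunc}. We claim that some halfspace with weights in $S$ has correlation at least $4\gamma$ with $y$.

In the first alternative of the theorem, $f$ itself is such a halfspace. In the second, Cauchy--Schwarz gives
\[
\E[yg]\ge\E[fg]-2\sqrt{\eta_0}\,\norm g_2\ge\kappa/4 .
\]
Since $b\perp\chi$, we have $|\E[y\ip bx]|\le\kappa/8$, and so $\E[y\clip_\Delta\ip ax]\ge\kappa/8$. Now
\[
\clip_\Delta\ip ax=\frac12\int_{-\Delta}^\Delta\sign(\ip ax-t)\,dt ,
\]
so $\E[y\sign(\ip ax-t)]\ge\kappa/(8\Delta)=4\gamma$ for some $t$. This proves the claim.

Compute the list $\cH$ of Lemma~\ref{lem:search} with $\zeta=\gamma/2$. It contains a halfspace with correlation at least $3\gamma$. Estimate the correlation of every member to within $\gamma$, and return the one with the largest estimate.
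\end{proof}

The remaining argument is smooth boosting \cite{Ser03}, in the potential-based form of \cite{KK09}. We include it for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Perturb the threshold of an optimal halfspace $f$ so that its hyperplane avoids the cube, and append a constant coordinate $1$ to each example. Then $f$ becomes a homogeneous halfspace and $B$ doubles. We keep the names $n$ and $B$.

Let $\omega(t)=\min(1,(1-t)_+)$ and $\Lambda(t)=\int_t^\infty\omega$. Then $\Lambda\ge0$, $\Lambda(0)=1/2$, and $\Lambda'=-\omega$ is $1$-Lipschitz. Fix a parameter $\tau\ge\opt/\eta_0$, start from the function $F=0$, and repeat the following.
\begin{enumerate}
\item Estimate $p=\E_\cD[\omega(yF(x))]$ to within $\tau$. If the estimate is at most $2\tau$, output $\sign F$.
\item Otherwise $p\ge\tau$. Let $\cD_F$ have density $\omega(yF(x))/p$ with respect to $\cD$. Apply Lemma~\ref{lem:weak} to $\cD_F$, obtain $h$, and replace $F$ by $F+\gamma\tau h$.
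\end{enumerate}
Under $\cD_F$ the marginal is $(B/\tau)$-dense and $f$ has error at most $\opt/\tau\le\eta_0$. So the lemma applies with $k=\ln(B/\tau)+O(1)$. Samples from $\cD_F$ are obtained by rejection, and a round takes time $\poly(n,B,1/\tau)$. In each round,
\[
\E_\cD\Lambda\bigl(y(F+\gamma\tau h)\bigr)\le\E_\cD\Lambda(yF)-\gamma\tau\cdot p\gamma+\tfrac12\gamma^2\tau^2\le\E_\cD\Lambda(yF)-\tfrac12\gamma^2\tau^2 .
\]
Hence there are at most $(\gamma\tau)^{-2}$ updates. The output is a majority of halfspaces, and its error is at most $\Pr[yF(x)\le0]\le p\le3\tau$.

As $\opt$ is unknown, we run this procedure for every $\tau=2^i\eps/4\le2$ with $i\ge0$, and abandon a run that exceeds its time bound. We estimate the error of each output to within $\eps/8$ and return the best one. If $\opt\le\eta_0$, then some $\tau$ on the list satisfies $\opt/\eta_0\le\tau\le2\opt/\eta_0+\eps/4$, and the final error is at most $6\opt/\eta_0+\eps$. If $\opt>\eta_0$, this bound holds trivially. So we may take $C=6/\eta_0$.
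\end{proof}

\section{Application to contaminated examples}\label{sec:contam}

When points are corrupted, the bounds \eqref{eq:moments} and \eqref{eq:trace} may fail. We restore them by filtering, as in \cite{DKKLMS16,DKS18}: a violation of either bound tells us which examples to discard.

\begin{lemma}[Light tails after filtering]\label{lem:filter}
Fix $\delta\in(0,1)$ and $\eta_1\in(0,1/8]$, and let $k$ be sufficiently large. Suppose that $\mu$ is the sum of a good measure $\nu\le e^k\cU$ and a bad measure of mass at most $\eta_1$. One can efficiently compute a subspace $S_0$ of dimension $O(k)$ and a randomized polynomial time rule for discarding samples, such that the rule discards mass at most $3\eta_1$ and the law of the surviving samples satisfies \eqref{eq:tails}. The constant $L$ depends only on $\delta$.
\end{lemma}

\begin{proof}
The rule is a sequence of filters. Let $\mu'$ denote the law of the samples that survive the filters chosen so far. A {\em score} is a polynomial time computable function $s(x,u)\in[0,s_{\max}]$ with
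\[
\E_\cU s\le e^{-k}\qquad\text{and}\qquad\E_{\mu'}s\ge4,
\]
where $s_{\max}=\poly(n,2^k)$ is fixed in advance. Given a score, we add a filter that draws a fresh noisy copy $u$ of $x$ and discards $x$ with probability $s(x,u)/s_{\max}$.

As long as the surviving mass is at least $1/2$, such a filter removes mass at least $2/s_{\max}$, of which at most $1/s_{\max}$ is good. So it removes at least $1/s_{\max}$ bad mass, and at least as much bad mass as good. One further filter, described below, removes good mass at most $\eta_1$. By induction, the total mass removed never exceeds $3\eta_1<1/2$, and at most $s_{\max}$ scores are ever used. We obtain scores from two tests.

\medskip\noindent{\bf The trace test.}
Given features $\Phi$, form the matrix $J$ of Lemma~\ref{lem:predict} for $\mu'$ and estimate $\tr J$ to within $1$. If the estimate is at most $2k+11$, the test passes. Then $\tr J\le3k$, which can replace \eqref{eq:trace} in the proof of that lemma.

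Otherwise $\tr J\ge2k+10$. Define $r$ as in that proof from estimates of $M$ and $G$, and let $s_0=\ip v{r(u)}-\frac12\norm{r(u)}^2$. The first inequality of \eqref{eq:trace} holds for every distribution, so accurate estimates give $\E_{\mu'}s_0\ge k+4$. Also $s_0\le\norm v^2/2\le2n$. By \eqref{eq:mgf} and $t_+\le e^t$, the function $(s_0-k)_+$ is a score.

\medskip\noindent{\bf The moment test.}
Let $P$ be an orthogonal projection and $1\le j\le k$. Let $\Psi(x)=(Px)^{\otimes j}$, written in an orthonormal basis of the range of $P$. Assume that the length of $\Psi$, its norm on surviving points and $\E_\cU\norm\Psi^4$ are at most $\poly(n,2^k)$. Put
\[
A=\E_{\mu'}[\Psi\Psi^\top],\qquad A_0=\E_\cU[\Psi\Psi^\top]+I,\qquad t=(2ek/j)^j .
\]
Estimate both matrices and compute the top generalized eigenvector. In this way we either find $c$ with $c^\top A_0c\le1$ and $c^\top Ac\ge5t$, or verify that $A\preceq6tA_0$.

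In the first case, $p=\ip c\Psi$ is a polynomial of degree at most $j$ with $\E_\cU p^2\le1$. Hypercontractivity \cite[Theorem 9.21]{OD14} gives $\E_\cU|p|^\alpha\le\alpha^{j\alpha/2}$ for all $\alpha\ge2$. Taking $\alpha=2k/j$,
\[
\E_\cU(p^2/t-1)_+\le\E_\cU(p^2/t)^{k/j}\le(2k/j)^k\,t^{-k/j}=e^{-k}.
\]
So $(p^2/t-1)_+$, capped at a value $s_{\max}$ that it does not exceed on surviving points, is a score.

In the second case the test passes. For a unit vector $z$ in the range of $P$, take $c=z^{\otimes j}$ to get
\[
\E_{\mu'}X^{2j}\le6t\bigl((2j)^j+1\bigr)\le12(4ek)^j .
\]
Since $\norm Z_{2j}=O(\sqrt j)$, it follows that $\norm Y_{2j}=O(\sqrt k)$. Thus \eqref{eq:moments} holds for these $z$ and all exponents up to $2j$, with a larger absolute constant $K$. We use this $K$ from now on.

\medskip\noindent{\bf Running the proof of Theorem~\ref{thm:tails}.}
First run the moment test with $P=I$ and $j=3$, and the trace test for the cubic features. Add filters until both pass for the same $\mu'$. Step 1 then gives a subspace $U$ of dimension $N=O(k^4)$ that satisfies \eqref{eq:fourth}. Later filters increase the expectation of a nonnegative function by a factor of at most $2$, so \eqref{eq:fourth} remains true with $8$ in place of $6$.

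Next discard all $x$ with $\norm{P_Ux}^2>4kN$. By Hoeffding's inequality in each of the $N$ coordinates of $U$, this removes good mass at most $2Ne^{-k}\le\eta_1$. The assumptions of the moment test now hold for $P=P_U$ and $j=2D$. Run that test and then the trace tests for the features of Steps 2 and 3, and start these three tests again whenever a filter is added. Once all three pass, $\mu'$ satisfies every moment and trace bound used in Steps 2 and 3. The rest of the proof is unchanged, with $L=2\ell+32/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contam}]
Make $f$ homogeneous and run the booster of Section~\ref{sec:learn} with $\tau\ge\eta/\eta_1$, for a small constant $\eta_1$ chosen below. The pointwise minimum of $\cD$ and $\cD^\star$ has mass at least $1-\eta$. Hence each $\cD_F$ is the sum of a bad measure of mass at most $\eta/\tau\le\eta_1$ and a good measure that is labeled by $f$ and has marginal at most $(B/\tau)\cU$. Apply Lemma~\ref{lem:filter} with $k=\ln(B/\tau)+O(1)$. In the law of the surviving examples, the good part has marginal at most $2e^k\cU$ and the bad part has mass at most $2\eta_1\le1/4$.

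Lemma~\ref{lem:thin} holds for this law. Indeed, the event of probability $1/2$ in its proof has good mass at least $1/4$, so the lower bound on $\cU(\Omega)$ loses only a factor of $4$. The other proofs in Section~\ref{sec:trunc}, and that of Lemma~\ref{lem:weak}, use the deficiency only through Lemma~\ref{lem:thin} and \eqref{eq:tails}. So Lemma~\ref{lem:weak} holds for the surviving examples, with new constants $\eta_0$ and $\gamma$ that do not depend on $\eta_1$.

Choose $\eta_1=\min(1/8,\eta_0/2,\gamma/12)$. The weak learner then returns a halfspace whose correlation with $y$ under $\cD_F$ is at least $(1-3\eta_1)\gamma-3\eta_1\ge\gamma/2$. Boosting with $\gamma/2$ in place of $\gamma$, and searching over $\tau$ as before, gives $\err_\cD(h)\le6\eta/\eta_1+\eps$. Passing from $\cD$ to $\cD^\star$ adds at most $\eta$.
\end{proof}

\end{document}
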